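\documentclass[11pt,oneside]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[0]{label=(\roman*),leftmargin=*}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Den}{\mathrm{Den}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\sH}{\mathsf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
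\newcommand{\BB}{\mathbb B}
\newcommand{\WW}{\mathbb W}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}

\title{A higher arithmetic Siegel--Weil formula for orthogonal groups over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li and Zhang identified the first central derivative of the local Siegel series of a quadratic lattice with an intersection number of special cycles on a GSpin Rapoport--Zink space. We extend this identity to derivatives of every order. Over any non-archimedean local field of odd residue characteristic, in particular over $\mathbb Q_p$, we construct virtual fundamental classes for special cycles with $r$ legs, and we prove that their degrees are the $r$-th central derivatives of the Siegel series. We deduce this from a formula for the whole Siegel series: it is the trace of Frobenius on the cohomology of a variety of lattices, graded by the eigenvalues of an arithmetic Hecke operator.
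\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The Siegel--Weil formula expresses representation numbers of quadratic forms through \emph{values} of Siegel Eisenstein series. Kudla's \emph{arithmetic Siegel--Weil formula} \cite{Kud} is its counterpart for the \emph{first central derivative}, with intersection numbers of special cycles in place of representation numbers. Its local form at odd primes of good reduction is due to Li and Zhang \cite[Theorem 1.2.1]{LZ}, following low dimensional cases such as \cite{GK,Ter}. They proved that
\begin{equation}\label{eq:LZ}
\Int(L)=\partial\Den(L)
\end{equation}
for every non-degenerate rank $n$ lattice $L$ of special quasi-endomorphisms on an $n$-dimensional GSpin Rapoport--Zink space over $\mathbb Q_p$. Later work treats more general base fields \cite{Li}, cases of bad reduction \cite{HZZ,HZ}, and the singular terms for $\mathrm{GSpin}(2,2)$ \cite{CZ}. All of these results concern the first derivative.

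For unitary groups over function fields, Feng, Yun and Zhang \cite{FYZ1} showed that the $r$-th central derivative is the degree of a special cycle on a moduli space of shtukas with $r$ legs. The question of an orthogonal analogue is raised in \cite[\S1.1]{LZ}. Over a $p$-adic field there is a difficulty already in stating such a formula. Shtukas with $r$ legs exist \cite{SW}, but their legs move in an $r$-fold product of $\Spec\mathbb Z_p$ with itself, which is not a scheme. So there is no regular formal scheme on which to intersect.

The main result of this paper extends \eqref{eq:LZ} to all $r$, in mixed as well as in equal characteristic. We get around the difficulty by moving one leg at a time. As far as we know, this is the first geometric formula for the higher derivatives of local densities over a $p$-adic field.

\subsection{Higher local arithmetic Siegel--Weil formula}\label{ss:main}
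Let $F$ be a non-archimedean local field whose residue field $\kappa=\mathbb F_q$ has odd characteristic $p$. Let $\varpi$ be a uniformizer and $k=\bar\kappa$. Let $\breve F$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. Fix a sign $\varepsilon$ and an integral quadratic $O_F$-lattice $L$ of rank $n\ge1$, and put $d=\val(L)$. There is a unique quadratic space
\[
V=L_F\perp Fe
\]
with the same discriminant as the self-dual lattice $H^\varepsilon_{n+1}$ (see \S\ref{ss:lattices}). It is either $H^\varepsilon_{n+1}\otimes F$ or the space $\mathbb V^\varepsilon_{n+1}$ of Hasse invariant $-1$ used in \cite{LZ}.

On the \emph{analytic side}, let $\Den^\varepsilon(X,L)\in\mathbb Z[X]$ be the normalized Siegel series (\S\ref{ss:siegel}). Its \emph{$r$-th central derivative} is
\[
\partial^r\Den(L):=\frac12\Big(-2X\frac{\mathrm d}{\mathrm dX}\Big)^r\Big|_{X=1}\big(X^{-d/2}\Den^\varepsilon(X,L)\big).
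\]

On the \emph{geometric side}, call two self-dual $O_{\breve F}$-lattices $M,M'\subseteq V_{\breve F}$ \emph{adjacent} if $M/(M\cap M')$ has length one. The \emph{special cycle with $r$ legs} is a projective perfect scheme $\cZ^r(L)$ over $k$. Its points are the chains
\[
(M_0,\dots,M_r),\qquad L\subseteq M_i=M_i^\vee,\qquad M_{i-1}\text{ adjacent to }M_i,\qquad M_0=\sigma(M_r).
\]
Its multiplicities come from arithmetic intersection theory. The quadric $\bP(M)$ of isotropic lines in $M$ is a regular scheme of dimension $n$, flat over $O_{\breve F}$. Orthogonality to the members of a basis of $L$ defines $n$ divisors on it. They meet only in the special fiber, and their common points correspond to the lattices adjacent to $M$ that contain $L$. Their intersection class, formed in families, is the weight of one step in a chain. Composing $r$ steps and intersecting with the graph of Frobenius, we obtain (Definition \ref{def:Int})
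\[
[\cZ^r(L)]\in H_0(\cZ^r(L),\Ql),\qquad \Int^r(L):=\tfrac12\deg\,[\cZ^r(L)].
\]
This follows the description of special cycles over function fields as traces of cohomological correspondences \cite{FYZ1,FYZ2}.

\begin{theorem}[\S\ref{ss:proof}]\label{thm:main}
For all $F$, $\varepsilon$ and $L$ as above, and all $r\ge0$,
\[
\Int^r(L)=\partial^r\Den(L).
\]
\end{theorem}

For $r=0$ this counts the self-dual $O_F$-lattices containing $L$. For $r=1$ it is the identity \eqref{eq:LZ}, in the following sense.

\begin{remark}[The case of one leg]\label{rem:one}
Let $F=\mathbb Q_p$, $n\ge2$ and $V=\mathbb V^\varepsilon_{n+1}$. Then $\Den^\varepsilon(1,L)=0$, so $\partial^1\Den(L)=\partial\Den(L)$. By the description of the Rapoport--Zink space through special lattices \cite[\S6.2]{HP}, $\cZ^1(L)$ has the same points as two copies of the special cycle $\cZ(L)$ of \cite{LZ}. This explains the factor $\frac12$. Our $n$ divisors are given by the Grothendieck--Messing equations of $\cZ(L)$ \cite[Lemma 4.6.2]{LZ}. Finally $\Int^1(L)=\Int(L)$. We obtain this last equality by comparing Theorem \ref{thm:main} with \eqref{eq:LZ}, so we do not claim a new proof of \eqref{eq:LZ}. The proof of Theorem \ref{thm:main} does not use \eqref{eq:LZ}.
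\end{remark}

\begin{remark}[Whittaker functions]
By \cite[Remark 3.4.9]{LZ}, the function $W^*(s)=q^{ds/2}\Den^\varepsilon(q^{-s},L)$ is the normalized local factor of a nonsingular Fourier coefficient of a Siegel Eisenstein series. Theorem \ref{thm:main} gives its whole Taylor expansion at the center:
\[
W^{*(r)}(0)=2^{1-r}(\log q)^r\cdot\Int^r(L).
\]
\end{remark}

\begin{remark}
We do not treat $p=2$. We also do not construct $[\cZ^r(L)]$ as a product of $n$ cycle classes on the moduli spaces of \cite{SW}.
\end{remark}

\subsection{The Siegel series as a graded trace}
The self-dual lattices containing $L$ form a projective perfect scheme $\cM_L$ over $\kappa$, a kind of affine Springer fiber. The weighted adjacency relation above defines an \emph{arithmetic Hecke operator} $\sH$ on $H^*(\cM_{L,k},\Ql)$, which commutes with the Frobenius $\Phi$. Theorem \ref{thm:main} follows from a more precise statement.

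\begin{theorem}[\S\ref{ss:proof}]\label{thm:graded}
The operator $\sH$ is semisimple, and its eigenvalues lie in $\{d,d-2,\dots,-d\}$. If $\mathcal H_i$ denotes the eigenspace for $d-2i$, then
\[
\Den^\varepsilon(X,L)=\sum_{i=0}^d\Tr(\Phi\mid\mathcal H_i)\,X^i .
\]
\end{theorem}

\subsection{Strategy and novelty of the proof}
There are three steps.

The first is to define $\sH$. The variety $\cM_L$ is singular in general, and the intersection takes place over its Witt vectors. A purity statement, proved by tilting, moves the intersection class to the special fiber (Lemma \ref{lem:purity}).

The second is to deform $O_F$ to $\kappa[[t]]$. We use a family of rings introduced by Bando \cite{Ban} in his work on the derived Satake category. The operator $\sH$ exists over the whole family, and we prove that the cohomology of $\cM_L$ is constant along it (Proposition \ref{prop:constant}).

The third step takes place in equal characteristic. As in \cite{FYZ1}, we deform $L$ to lattices with squarefree determinant, where $\sH$ becomes the adjacency operator of a cube. We do this inside the space of pencils $tS-B$ of quadratic forms in $2g+1$ variables. There the lattices correspond to common isotropic subspaces of the pencil. The Fourier transform of this family of subspaces, which is supported on matrices of square zero, was studied by Chen, Vilonen and Xue \cite{CVX}. We show that the Siegel series has a Fourier transform of the same shape. Thus both sides of Theorem \ref{thm:graded} lie in one space of functions of dimension $g+1$, and it is enough to compare them on generic pencils.

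Convolution operators on generalized affine Springer fibers, with a fixed leg and over $\mathbb C((t))$, appear in \cite{HKW}.

\subsection{The structure of the paper}
After fixing notation in \S\ref{s:notation}, we collect the facts about local densities in \S\ref{s:den} and construct the special cycles in \S\ref{s:cycles}. The reduction to equal characteristic is in \S\ref{s:transfer}. The two Fourier transforms are studied in \S\ref{s:geo} and \S\ref{s:ana}, and the theorems are proved in \S\ref{s:proof}.

\section{Notations and conventions}\label{s:notation}

\subsection{Notations on quadratic lattices}\label{ss:lattices}
We follow \cite{LZ}. Lattices are non-degenerate, with bilinear form $(\ ,\ )$. A lattice $L$ is \emph{integral} if $L\subseteq L^\vee$, and then $\val(L)$ is the length of $L^\vee/L$. We write $H_m^\varepsilon$ for the self-dual lattice of rank $m$ whose discriminant $(-1)^{\binom m2}\det$ has quadratic character $\varepsilon$.

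For $L$ and $V$ as in \S\ref{ss:main}, choose an orthogonal basis $x_1,\dots,x_n$ of $L$ and scale $x_{n+1}=e$ so that
\begin{equation}\label{eq:basis}
(x_i,x_i)=[u_i]\varpi^{a_i},\qquad u_i\in\kappa^\times,\qquad a_{n+1}=a_1+\dots+a_n=d.
\end{equation}
Here $[\ ]$ is the Teichm\"uller lift.

\subsection{Notations on correspondences}\label{ss:corr}
A \emph{variety} is the perfection of a separated scheme of finite type over $\kappa$ or $k$. Perfection does not change \'etale sheaves or the six operations \cite[Appendix A]{Zhu}. Fix a prime $\ell\ne p$. Traces on cohomology are alternating sums.

An \emph{oriented correspondence} on a variety $X$ is a morphism $(h_0,h_1):C\to X\times X$ with $h_0$ proper, together with a class $\eta\in H^0(C,h_0^!\Ql)$. It acts on $H^*(X_k)$ by $h_1^*$ followed by the map $Rh_{0*}\Ql\to\Ql$ adjoint to $\eta$. If $\pi:X\to B$ satisfies $\pi h_0=\pi h_1$, it acts in the same way on $R\pi_*\Ql$. Oriented correspondences can be composed.

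Suppose that $C$ is the perfection of a closed subscheme of a smooth $X$-scheme $P$ of relative dimension $c$. Then canonically
\begin{equation}\label{eq:orient}
H^0(C,h_0^!\Ql)=H^{2c}_C(P,\Ql(c)).
\end{equation}
In these terms $\eta$ acts by cup product and integration along the fibers of $P$, so its action commutes with base change on $B$.

Let $X$ be proper over $k$, and let $\mathrm{Fix}\subseteq C$ be the locus $h_0=h_1$. The Lefschetz--Verdier formula \cite[\S1.2]{Var} attaches to $\eta$ a \emph{trace class} in $H_0(\mathrm{Fix},\Ql)$, whose degree is the trace of the correspondence on $H^*(X)$. For a cycle on the square of a smooth variety, it is the intersection with the diagonal. The trace class commutes with proper pushforward, so it does not depend on the choice of models of finite type.

\section{Local densities of quadratic lattices}\label{s:den}

\subsection{The Siegel series}\label{ss:siegel}
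Let $T$ be a Gram matrix of $L$. The \emph{local density} $\Den(M,L)$ is the volume of the fiber over $T$ of the Gram map $M^n\to\Sym_n(O_F)$, where the source and the target have volume one. As in \cite[Definition 3.4.2]{LZ}, the \emph{normalized Siegel series} is the polynomial satisfying
\[
\Den^\varepsilon(q^{-j},L)=\frac{\Den(H^\varepsilon_{n+1+2j},L)}{\Den(H^\varepsilon_{n+1+2j},H^\varepsilon_n)},\qquad j\ge0.
\]

\begin{lemma}\label{lem:den}\quad
\begin{enumerate}
\item If $L=L^\flat\perp K$ with $K$ self-dual, then $\Den^\varepsilon(X,L)=\Den^{\varepsilon'}(X,L^\flat)$, where $\varepsilon'$ is the sign of the orthogonal complement of $K$ in $H^\varepsilon_{n+1}$.
\item If $d=0$, then $\Den^\varepsilon(X,L)=1$. If $d=1$, then $\Den^\varepsilon(X,L)=1+wX$, where $w=1$ if some self-dual $O_F$-lattice in $V$ contains $L$, and $w=-1$ otherwise.
\item Let $n=2g+1$ and $x=\varepsilon q^{-g-1}X$, and let $\psi$ be an unramified additive character of $F$. Then
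\[
(1-x)\prod_{i=1}^g(1-q^{2i}x^2)\cdot\Den^\varepsilon(X,L)=\sum_{b\in\Sym_n(F/O_F)}\psi(\tr bT)\,x^{\deg b},
\]
where $\deg b$ is the colength of $\{z\in O_F^n:bz\in O_F^n\}$ in $O_F^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \cite[Remark 3.4.8]{LZ}. The shape of the polynomial in (ii) is given by \cite[Theorem 3.4.5]{LZ}, and its value at $1$ is nonzero exactly when $L$ embeds in $H^\varepsilon_{n+1}$. Part (iii) is the classical expansion of the Siegel series. It follows from Fourier inversion, because the integral of $\psi(\tr b\,(y,y))$ over $y\in(H^\varepsilon_{2h})^n$ is $(\varepsilon q^{-h})^{\deg b}$. The factor on the left is the normalizing polynomial of \cite[Definition 3.4.1]{LZ}.
\end{proof}

\subsection{Independence of the field}
The next lemma is also visible in the known explicit formulas for the Siegel series, such as \cite{Kat}. We give a proof that is valid in both characteristics.

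\begin{lemma}\label{lem:indep}
The polynomial $\Den^\varepsilon(X,L)$ depends only on $\kappa$, $\varepsilon$ and the $u_i,a_i$ in \eqref{eq:basis}, and not on $F$.
\end{lemma}

\begin{proof}
We prove this for $\Den(H_m^\varepsilon,L)$ with $m$ large, by induction on $n$ and then on $d$. If $d=0$, it is a count over $\kappa$. Otherwise let $a=a_n\ge1$ be the largest of $a_1,\dots,a_n$. Let $L^\flat=\langle x_1,\dots,x_{n-1}\rangle$, with Gram matrix $T^\flat$, and put $u=[u_n]$. A primitive vector of norm $u\varpi^a$ in $H_m^\varepsilon$ has orthogonal complement $H^\varepsilon_{m-2}\perp\langle-u\varpi^a\rangle$. Separating the imprimitive and the primitive images of $x_n$ gives
\[
\Den(H^\varepsilon_m,L)=q^{n+1-m}\Den\big(H_m^\varepsilon,L^\flat\perp\langle\varpi^{-1}x_n\rangle\big)+c\int_{O_F^{n-1}}\Den\big(H^\varepsilon_{m-2},T^\flat+u\varpi^az\,{}^tz\big)\,\mathrm dz,
\]
where $q^{m-1}c$ is the number of nonzero isotropic vectors in $H^\varepsilon_m\otimes\kappa$.

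Put $v=\sum_i z_i[u_i]^{-1}\varpi^{a-a_i}x_i\in L^\flat$ and $\nu=1+u\varpi^{-a}(v,v)$. The quadratic form in the integral is $(y,y)+u\varpi^{-a}(v,y)^2$. If $\nu\equiv1\bmod\varpi$, it is isometric to $L^\flat$ by a map $y\mapsto y+\gamma\varpi^{-a}(v,y)v$. Otherwise $v$ has valuation $a$ and splits off from $L^\flat$, and the new form is obtained by multiplying $(v,v)$ by $\nu$. So its Jordan invariants are determined by $z\bmod\varpi$ together with the valuation and the leading coefficient of $\nu$. On a residue class of $z$ where $\nu\equiv0$, the function $\nu$ is equidistributed in $\varpi O_F$ by Hensel's lemma. Hence the integral is independent of $F$.
\end{proof}

\section{Special cycles with $r$ legs}\label{s:cycles}

We make all constructions in a family over the perfect affine line $\BB$ over $\kappa$, with coordinate $\lambda$. The objects of the introduction are the fibers at $\lambda=1$.

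\subsection{A family of rings}
For a perfect $\kappa$-algebra $R$, let $\WW(R)=W(R)\otimes_{W(\kappa)}O_F$ if $F$ is $p$-adic, and $\WW(R)=R[[\varpi]]$ otherwise. For $\lambda\in R$ put, as in \cite{Ban},
\[
A=A(R):=\WW(R)[[t]]/(\varpi-[\lambda]t).
\]
This ring is $t$-adically complete and $t$-torsion free, and $A/t=R$. So each element has a unique expansion $\sum_i[c_i]t^i$. If $\lambda=1$, then $A=\WW(R)$ and $t=\varpi$. If $\lambda=0$, or if $F$ has characteristic $p$, then $A=R[[t]]$. If $R$ is a field, then $A$ is a discrete valuation ring.

\begin{lemma}[Purity]\label{lem:purity}
Let $P$ be a smooth $A$-scheme, $P_0\subseteq P$ the divisor $t=0$, and $Z\subseteq P_0$ a closed subset. Multiplication by the class $\cl(P_0)$ is an isomorphism
\[
H^{*}_Z(P_0,\mathbb Z/\ell^j)\xrightarrow{\ \sim\ }H^{*+2}_Z(P,\mathbb Z/\ell^j(1)).
\]
\end{lemma}

\begin{proof}
We must show that $\mathbb Z/\ell^j\to i^!\mathbb Z/\ell^j(1)[2]$ is an isomorphism, where $i:P_0\to P$. By smooth base change we may take $P=\Spec A$. Fix a geometric point $s$ of $\Spec R$, and let $R'$ run over its affine \'etale neighborhoods. The Fujiwara--Gabber theorem \cite[Theorem 6.11]{BM} says that for a $t$-henselian ring, the cohomology of the locus $t\ne0$ is unchanged by $t$-adic completion. So we must show that
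\[
K^*=\varinjlim_{R'}H^*\big(A(R')[1/t],\mathbb Z/\ell^j\big)
\]
is free on $1$ and the Kummer class of $t$. If $A=R[[t]]$, the same theorem lets us replace $A$ by $R[t]$, and the claim is relative purity for the affine line.

In general, let $A_\infty$ be the $t$-adic completion of $\bigcup_cA(R')[t^{1/p^c}]$. Each ring in the union is free of $p$-power rank over $A(R')$. The trace maps and the Fujiwara--Gabber theorem therefore show that $H^*(A(R')[1/t])$ injects into $H^*(A_\infty[1/t])$. Let $R^\flat$ be the $t$-adically completed perfection of $R'[t]$. Then $A_\infty=\WW(R^\flat)/(\varpi-[\lambda t])$ is perfectoid, with tilt $R^\flat$. Tilting preserves the \'etale cohomology of the locus $t\neq0$ \cite[Theorem 2.2.7]{CS}, so, functorially in $R'$,
\[
H^*(A_\infty[1/t])\cong H^*(R^\flat[1/t])\cong H^*(R'((t))).
\]
By the case already treated, $K^c=0$ for $c\ge2$, and $K^0$ and $K^1$ have order at most $\ell^j$. The classes of $1$ and $t$ have order exactly $\ell^j$, as one sees over the discrete valuation ring $A(\kappa(s))$.
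\end{proof}

\subsection{Varieties of self-dual lattices}
Given $u_i\in\kappa^\times$ and $a_i\ge0$, let $\Lambda=\bigoplus_{i=1}^mAx_i$ be the orthogonal sum with $(x_i,x_i)=[u_i]t^{a_i}$. A \emph{lattice} is a finite projective $A$-submodule of $\Lambda[1/t]$ that spans it. Let $\bM_\Lambda$ be the functor sending $(R,\lambda)$ to the set of self-dual lattices containing $\Lambda$.

\begin{lemma}\label{lem:proj}
The lattices between $\Lambda$ and $\Lambda^\vee$ form a variety that is projective over $\BB$, and $\bM_\Lambda$ is a closed subvariety of it.
\end{lemma}

\begin{proof}
A finitely presented $A$-module killed by a power of $t$ has projective dimension at most one if and only if the length of its fibers is locally constant on $\Spec R$. Indeed, if the length is $l$ everywhere, the expansions $\sum[c_i]t^i$ show that the Fitting ideal is $(t^l)$, and Cramer's rule gives locally a square presentation. The converse follows by taking the determinant of such a presentation. The same statement holds over $\WW(R)$, which is the case $\lambda=1$.

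Now $\Lambda^\vee/\Lambda$ is a quotient of the free $\WW(R)$-module on the elements $t^{-c}x_i$, $1\le c\le a_i$. So the lattices in question correspond to the $\WW(R)$-lattices in this free module that contain the relations and have $t$-stable image. These conditions are closed, and so is self-duality. The $\WW(R)$-lattices of bounded colength in a free module form a projective variety by \cite{BS}.
\end{proof}

Let $\bM=\bM_\Lambda$ for the data \eqref{eq:basis}, with $m=n+1$. We still write $L$ for the span of $x_1,\dots,x_n$. A self-dual lattice $M\supseteq L$ automatically contains $e$. Indeed $\det M=t^{-d}\det\Lambda$, so for $y\in M$ the relation $x_1\wedge\dots\wedge x_n\wedge y\in\det M$ gives $(y,e)\in A$. Thus the fiber of $\bM$ at $\lambda=1$ is $\cM_L$.

\subsection{The arithmetic Hecke operator}\label{ss:hecke}
Let $P_0\to\bM$ be the smooth quadric bundle of isotropic lines $\omega\subseteq M/tM$. It has relative dimension $n-1$. Let $\Hk$ be the perfection of the closed subscheme $\omega\perp L$, and $h_0:\Hk\to\bM$ the projection. Given a point $(M,\omega)$, lift $\omega$ to an isotropic line $\tilde\omega\subseteq M$ and put
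\[
h_1(M,\omega):=\{y\in M:(y,\tilde\omega)\subseteq tA\}+t^{-1}\tilde\omega .
\]
This is the usual construction of a neighboring lattice, and it does not depend on the lift. It identifies $\Hk$ with the variety of adjacent pairs in $\bM$.

We now orient this correspondence. Let $\Spec R\to\bM$ be a morphism from an affine variety, given by a lattice $M$. Let $\bP(M)\to\Spec A$ be the smooth quadric of isotropic lines $\omega\subseteq M$. Its divisor $t=0$ is $P_{0,R}$. Each $x\in L$ defines a section $(x,\cdot)$ of $\omega^{-1}$, with zero locus $D(x)$. Kummer theory gives a class $\cl(D(x))\in H^2_{D(x)}(\bP(M),\mathbb Z/\ell^j(1))$.

Away from $t=0$, the only line orthogonal to $L$ is spanned by $e$, and it is not isotropic. So $D(x_1)\cap\dots\cap D(x_n)=\Hk_R$ as sets. By Lemma \ref{lem:purity} there is a unique class $\eta_R\in H^{2n-2}_{\Hk_R}(P_{0,R},\mathbb Z/\ell^j(n-1))$ with
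\begin{equation}\label{eq:eta}
\eta_R\cdot\cl(P_{0,R})=\cl(D(x_1))\cdots\cl(D(x_n)).
\end{equation}
The right side is the localized top Chern class of $\mathrm{Hom}(L,\omega^{-1})$, so it does not depend on the basis of $L$. By uniqueness, $\eta_R$ is compatible with change of $R$ and of $j$.

By Lemma \ref{lem:proj} and Jouanolou's trick, some torsor under a vector bundle on $\bM$ is affine. Pullback to this torsor does not change cohomology with supports, and every morphism from an affine variety to $\bM$ lifts to it. Hence the $\eta_R$ come from a unique class over $\bM$. Passing to the limit in $j$ and using \eqref{eq:orient}, we obtain
\[
\eta\in H^{2n-2}_{\Hk}(P_0,\Ql(n-1))=H^0(\Hk,h_0^!\Ql).
\]

\begin{definition}
The \emph{arithmetic Hecke operator} $\sH$ is the action of the oriented correspondence $(\Hk,\eta)$ on the cohomology of $\bM_k$, or of any of its fibers over $\BB$. It is defined over $\kappa$, so it commutes with $\Phi$.
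\end{definition}

\subsection{Special cycles and their degrees}
We now restrict to $\lambda=1$ and extend scalars to $k$. The Frobenius endomorphism $\Phi$ of $\cM_{L,k}$ sends $M$ to $\sigma(M)$. The $r$-fold composite of $(\Hk,\eta)$ is the variety $\Hk^r$ of chains $(M_0,\dots,M_r)$ of adjacent lattices containing $L$. It carries a class $\eta^r\in H^0(\Hk^r,h_0^!\Ql)$, where $h_i$ denotes the projection to $M_i$.

\begin{definition}\label{def:Int}
The \emph{special cycle} $\cZ^r(L)$ is the fixed locus of the correspondence $(h_0,\Phi\circ h_r)$ on $\cM_{L,k}$. Its \emph{virtual fundamental class} $[\cZ^r(L)]$ is the trace class of $\eta^r$. We put $\Int^r(L):=\frac12\deg\,[\cZ^r(L)]$.
\end{definition}

By the Lefschetz--Verdier formula,
\begin{equation}\label{eq:LV}
2\,\Int^r(L)=\Tr\big(\sH^r\Phi\mid H^*(\cM_{L,k},\Ql)\big).
\end{equation}

\begin{lemma}[Cancellation]\label{lem:cancel}
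In the situation of Lemma \ref{lem:den} (i), with $L^\flat\ne0$, there is an isomorphism $\cM_{L^\flat}\cong\cM_L$ over $\kappa$ that respects $\sH$.
\end{lemma}

\begin{proof}
The isomorphism is $M^\flat\mapsto M=M^\flat\perp K$. The divisors attached to a basis of $K$ cut out $\bP(M^\flat)$ transversally in $\bP(M)$. So the class $\eta$ for $L$ is the Gysin image of the class for $L^\flat$, and the two agree under \eqref{eq:orient}.
\end{proof}

\begin{example}\label{ex:rank1}
Let $n=1$. Then $V_{\breve F}$ is a hyperbolic plane, and $\cM_L$ has $d+1$ geometric points $M^{(0)},\dots,M^{(d)}$. In a hyperbolic basis of $M^{(a)}$, the coordinates of $x_1$ have valuations $a$ and $d-a$. The quadric is two copies of $\Spec O_{\breve F}$, on which $D(x_1)$ has lengths $a$ and $d-a$. Therefore
\[
(\sH\phi)(a)=a\,\phi(a-1)+(d-a)\,\phi(a+1).
\]
In particular, by Lemma \ref{lem:cancel}, whenever $\val(L)=1$ the variety $\cM_L$ has two geometric points and $\sH$ exchanges them.

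If $\varepsilon=-1$, then $\sigma(M^{(a)})=M^{(d-a)}$. For odd $d$, the cycle $\cZ^1(L)$ has two points, each of multiplicity $(d+1)/2$. This is the length in Gross's theorem on canonical liftings \cite{Gro}. For $d=r=3$, counting weighted paths gives $\Int^3(L)=6+6+8+6=26$. On the other side $\Den^-(X,L)=1-X+X^2-X^3$, and $\partial^3\Den(L)=3^3-1$.
\end{example}

\section{Reduction to equal characteristic}\label{s:transfer}

\subsection{Constancy of cohomology}
In this subsection we work over $k$. Call a variety $f:Y\to\BB_k$ \emph{constant} if all the sheaves $R^if_!\Ql$ are constant. Since $H^1(\BB_k,\Ql)=0$, constant sheaves are closed under extensions. So a variety is constant if it has a finite stratification by constant varieties. By the K\"unneth formula, a fiber product over $\BB_k$ of constant varieties is constant.

\begin{proposition}\label{prop:constant}
For every $\Lambda$, the variety $\bM_{\Lambda,k}$ is constant.
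\end{proposition}

\begin{proof}
Over $k$ we may assume that all $u_i=1$. We use induction on $\sum a_i$. If this sum is zero, then $\bM_\Lambda=\BB$. Otherwise let $a=a_1\ge1$ be the largest exponent. The closed subvariety where $t^{-1}x_1\in M$ is empty if $a=1$, and is constant by induction if $a\ge2$. It remains to treat its complement $U$, over which $(x_1,\cdot):M\to A$ is surjective. Consider
\[
\widetilde U=\{(M,y):\ M\in U,\ y\in M/\Lambda,\ (y,x_1)\equiv1\bmod t^a\}.
\]

\emph{The projection to $M$.} The map $f:\widetilde U\to U$ is a torsor under $(M\cap x_1^\perp)/(\Lambda\cap x_1^\perp)$. Let $U'\to U$ parametrize the complete chains of lattices between $\Lambda\cap x_1^\perp$ and $M\cap x_1^\perp$. It is proper by Lemma \ref{lem:proj}. Its geometric fibers are nonempty and connected, since at each step of a chain the choices form a projective space. Over $U'$, the map $f$ becomes a tower of torsors under line bundles. So $Rf_!\Ql$ is a shift of a sheaf that becomes constant of rank one on $U'$. By proper base change, that sheaf is already constant on $U$. It therefore suffices to show that $\widetilde U$ is constant.

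\emph{The projection to $y$.} Write $y=t^{-a}x_1+\sum_{i\ge2}c_it^{-a_i}x_i$ with $c_i\in A/t^{a_i}$. Since $(y,y)\in A$, the vector $y$ lies in the variety
\[
Y:\qquad 1+\sum_{i\ge2}c_i^2\,t^{a-a_i}=0\quad\text{in }A/t^a .
\]
The fiber of $\widetilde U$ over $y\in Y$ consists of all self-dual lattices containing $\Lambda+Ay$.

The reductions $\bar c_i\in R$, for the indices $i\geq2$ with $a_i=a$, lie on the affine quadric $1+\sum\bar c_i^2=0$. Stratify this quadric by affine varieties such that on each one, $\bar c_j$ and $\bar c_j-\iota$ are invertible for some such index $j$ and some $\iota\in k$ with $\iota^2=-1$. Let $Y'\subseteq Y$ be the preimage of a stratum. By Hensel's lemma, $c_j$ is determined on $Y'$ by $\bar c_j$ and the other $c_i$. So $Y'$ is the product of the stratum, an affine space and $\BB_k$. In particular it is affine and constant.

Lift the universal vector $y$ over $Y'$ to $\Lambda^\vee$. Put $y_0=t^{-a}(x_1+[\iota]x_j)$, which is isotropic, and $v=y-y_0$. Then
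\[
(v,v)=(y,y)-2t^{-a}(1+[\iota]c_j)\in t^{-a}A^\times .
\]
As $t^a\Lambda^\vee\subseteq\Lambda$, the reflection $s_v$ preserves $\Lambda$, and
\[
s_v(y)=y_0-\frac{(y,y)}{(v,v)}\,v\equiv y_0\pmod\Lambda .
\]
Hence $s_v$ identifies the part of $\widetilde U$ over $Y'$ with $Y'\times_{\BB_k}\bM_{\Lambda+Ay_0}$. The lattice $\Lambda+Ay_0$ is the orthogonal sum of the self-dual plane $\langle x_1,y_0\rangle$ and the $Ax_i$ with $i\ne1,j$. So $\bM_{\Lambda+Ay_0}$ is constant by induction, and therefore so is $\widetilde U$.
\end{proof}

\subsection{The reduction}

\begin{corollary}\label{cor:transfer}
Theorem \ref{thm:graded} holds for $F$ if it holds for $\kappa((t))$.
\end{corollary}

\begin{proof}
Let $L_0$ be the $\kappa[[t]]$-lattice with the same $u_i$ and $a_i$ as $L$. The fibers of $\bM$ at $0$ and $1$ are $\cM_{L_0}$ and $\cM_L$. By Lemma \ref{lem:proj} and Proposition \ref{prop:constant}, the restriction maps
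\[
H^*(\cM_{L_0,k})\longleftarrow H^*(\bM_k)\longrightarrow H^*(\cM_{L,k})
\]
are isomorphisms. They commute with $\sH$ and $\Phi$. The two Siegel series agree by Lemma \ref{lem:indep}.
\end{proof}

\section{Fourier transform: the geometric side}\label{s:geo}

\subsection{Pencils of quadratic forms}\label{ss:pencil}
Fix $N=2g+1$, a non-degenerate symmetric form $S$ on $E=\kappa^N$, and $c\in\kappa^\times$. In this section and the next, $\varepsilon$ is the quadratic character of $(-1)^{g+1}c$. Let $\cA$ be the variety of symmetric forms on $E$. For $B\in\cA(R)$ put
\[
T_B=tS-B,\qquad D_B=\det T_B,\qquad L_B=(E\otimes R[t],\,T_B),\qquad \Lambda_B=L_B\perp R[t]e,
\]
where $(e,e)=cD_B$. Let $\pi:\cX\to\cA$ parametrize the self-dual $R[t]$-lattices $M\subseteq\Lambda_B[1/D_B]$ containing $L_B$. As before, they contain $e$. So $\cX$ is closed in a Grassmannian of the vector bundle $\Lambda_B^\vee/\Lambda_B$, and $\pi$ is projective.

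The isotropic lines in $M$ form a quadric bundle over $\cX\times\mathbb A^1_t$, which is smooth of relative dimension $N$ over $\cX$. The locus $\omega\perp L_B$ lies over $D_B=0$, so it is proper over $\cX$. Passing to the neighboring lattice makes it a correspondence on $\cX$ over $\cA$. By \eqref{eq:orient}, the product of the $N$ classes $\cl(D(x))$, for $x$ in a basis of $E$, orients it. We obtain an endomorphism $\sH$ of
\[
\mathcal K:=R\pi_*\Ql .
\]

Let $B\in\cA(\kappa)$. A lattice $M$ is determined by its completions at the roots $z\in k$ of $D_B$, and the correspondence is a disjoint union indexed by these roots. Near each root, its orientation is the one defined by \eqref{eq:eta}. Writing $L_{B,z}$ for the completion of $L_B$ at $z$, we get
\begin{equation}\label{eq:product}
H^*(\cX_{B,k})=\bigotimes_zH^*(\cM_{L_{B,z}}),\qquad \sH=\sum_z\sH_z .
\end{equation}
At a closed point $v$ of $\mathbb A^1_\kappa$, the local sign is $\varepsilon_v=\varepsilon^{\deg v}$.

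Call $B$ \emph{generic} if $D_B$ is squarefree. By Example \ref{ex:rank1}, $\cX_{B,k}$ is then the set of vertices of an $N$-dimensional cube, and $\sH$ is its adjacency operator. Each of $N,N-2,\dots,-N$ is an eigenvalue.

\subsection{Lattices and isotropic subspaces}
Let $\mathrm{OGr}_j$ be the variety of $j$-dimensional $S$-isotropic subspaces of $E$. For $0\le j\le g$ it is a flag variety, so it is geometrically connected and simply connected. Put
\[
\mathcal U=\{(B,U)\in\cA\times\mathrm{OGr}_g:\ B|_U=0\},\qquad \mathcal T=\Spec\kappa[\zeta]/(\zeta^2-(-1)^{g+1}c).
\]

\begin{proposition}\label{prop:fano}
There is an isomorphism $\mathcal U\times\mathcal T\cong\cX$ over $\cA$.
\end{proposition}

\begin{proof}
Given $(B,U,\zeta)$, put $W=E/U$ and give $M=W[t]\oplus W^*[t]$ the hyperbolic form. Since $T_B$ vanishes on $U$, the projection $E\to W$ lifts to an isometric map $L_B\to M$. Two lifts differ by an alternating form on $W[t]$, and hence by an isometry of $M$ of determinant one. The cross product $e'\in M$ of the basis of $E$ is orthogonal to $L_B$ and has norm $(-1)^{g+1}D_B$. So $e\mapsto\zeta e'$ makes $M$ a point of $\cX$. This defines a proper morphism $\mathcal U\times\mathcal T\to\cX$. As both sides are perfect, it suffices to show that it is bijective on geometric points.

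Let $M$ be a geometric point of $\cX$. At $t=\infty$, the span of $E$ and $t^{-g}e$ is the unique lattice that contains $E$ and is self-dual for $t^{-1}(\ ,\ )$. It extends $M$ to a vector bundle $\overline M$ on $\mathbb P^1$ with a perfect pairing into $\cO(1)$, and $E\subseteq H^0(\overline M)$. Let $\overline M^{\ge j}$ be the sum of the summands of degree at least $j$. Then $(\overline M^{\ge j})^\perp=\overline M^{\ge2-j}$. So $\overline M^{\ge2}$ is isotropic and orthogonal to $E$, and it must be zero. Therefore
\[
\overline M\cong\cO^{g+1}\oplus\cO(1)^{g+1},
\]
and $\overline M^{\ge1}$ is Lagrangian. The kernel $U$ of $E\to H^0(\overline M/\overline M^{\ge1})$ has dimension at least $g$ and is isotropic for both $S$ and $B$. So it has dimension $g$. Choosing a Lagrangian complement to $\overline M^{\ge1}$ over $\mathbb A^1$ shows that $M$ arises from $U$ and some $\zeta$.

Conversely, let $M$ arise from $(U,\zeta)$. We may choose the lift to be of degree at most one in $t$. By the uniqueness of the extension at $\infty$, we have $\overline M=(W\otimes\cO)\oplus(W^*\otimes\cO(1))$, so $U$ is determined by $M$. The two values of $\zeta$ give lattices exchanged by the reflection in $e$. If they were equal, this reflection would preserve the Lagrangian $\overline M^{\ge1}$, which is impossible for an isometry of determinant $-1$.
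\end{proof}

\subsection{The Fourier transform of $\mathcal K$}
Fix a nontrivial character $\psi_0:\kappa\to\Ql^\times$. The dual of $\cA$ is the space $\Sym^2E$ of symmetric matrices $Y$, under the pairing $\tr(YB)$. For $0\le j\le g$, let $\cO_j\subseteq\Sym^2E$ be the locus where $Y$ has rank $j$ and $YSY=0$. The second condition says that the image of $Y$ is isotropic. So $\cO_j$ is open in a vector bundle over $\mathrm{OGr}_j$, and it is geometrically irreducible of dimension $j(N-j)$.

\begin{definition}
Let $\mathcal F$ be the space of functions $\cA(\kappa)\to\Ql$ whose Fourier transform is supported on $\bigcup_j\cO_j(\kappa)$ and is constant on each $\cO_j(\kappa)$. It has dimension $g+1$.
\end{definition}

\begin{proposition}\label{prop:geo}
There is a decomposition $\mathcal K=\bigoplus_{i=0}^N\mathcal K_i$ such that $\sH$ acts on $\mathcal K_i$ by $N-2i$. The function $B\mapsto\Tr(\Phi\mid\mathcal K_{i,B})$ lies in $\mathcal F$.
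\end{proposition}

\begin{proof}
We first compute the Fourier transform as in \cite{CVX}. The variety $\mathcal U$ is a subbundle of the trivial vector bundle $\cA\times\mathrm{OGr}_g$. Its annihilator is
\[
\mathcal U^\perp=\{(Y,U):Y\in\Sym^2U\},
\]
which is smooth of dimension $g(g+1)$. Let $\rho:\mathcal U^\perp\to\Sym^2E$ be the projection. The Fourier--Deligne transform exchanges the constant sheaves on a subbundle and on its annihilator, and it commutes with proper pushforward on the base \cite[\S1.2]{Lau}. By Proposition \ref{prop:fano}, the transform of $\mathcal K$ is therefore $R\rho_*\Ql\otimes H^0(\mathcal T_k)$, up to shift and twist.

The fiber of $\rho$ over a point of $\cO_j$ is the variety of maximal isotropic subspaces in a space of dimension $N-2j$. It is irreducible of dimension $\frac12(g-j)(g-j+1)$, which is half the codimension of $\cO_j$ in the image of $\rho$. By the decomposition theorem for semismall maps \cite{BoM}, a shift of $R\rho_*\Ql$ is the sum of the $g+1$ intersection complexes of the closures of the $\cO_j$. The Fourier--Deligne transform preserves simple perverse sheaves \cite[\S1.3]{Lau}. Hence $\mathcal K[\dim\cA]$ is perverse, of length $2(g+1)=N+1$ over $k$.

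On a generic stalk, $\sH$ has the $N+1$ eigenvalues $N-2i$. So these are all its eigenvalues on $\mathcal K$, and each generalized eigenspace $\mathcal K_i$ is geometrically simple. By Schur's lemma, $\sH$ is a scalar on $\mathcal K_i$.

The transform of $\mathcal K_i$ is a direct summand of that of $\mathcal K$, so it is supported on $\bigcup_j\cO_j$. Over $\cO_j$, the map $\rho$ is pulled back from a smooth proper family over the simply connected variety $\mathrm{OGr}_j$. So the cohomology sheaves of the transform of $\mathcal K_i$ are geometrically constant on $\cO_j$, and their Frobenius traces are constant on $\cO_j(\kappa)$.
\end{proof}

\section{Fourier transform: the analytic side}\label{s:ana}

\subsection{The Siegel series of a pencil}
Keep the notation of \S\ref{ss:pencil}. For $B\in\cA(\kappa)$ define
\[
\Den_B(X):=\prod_v\Den^{\varepsilon_v}(X^{\deg v},L_{B,v}),
\]
where $v$ runs over the closed points of $\mathbb A^1_\kappa$. Only the zeros of $D_B$ contribute.

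\begin{proposition}\label{prop:ana}
Each coefficient of $\Den_B(X)$, as a function of $B$, lies in $\mathcal F$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set of symmetric $N\times N$ matrices over $\kappa(t)$ that vanish at $\infty$, and expand $b\in\mathcal R$ as $b=b_1t^{-1}+b_2t^{-2}+\cdots$. Let $\deg b$ be the codimension of
\[
J_b=\{z\in\kappa[t]^N:bz\in\kappa[t]^N\}
\]
in $\kappa[t]^N$. There are finitely many $b$ of each degree. Multiply the identities of Lemma \ref{lem:den} (iii) over all $v$, using the characters obtained from $\psi_0$ and the residue. Partial fractions and the residue theorem give
\[
\Den_B(X)=Z(X)\sum_{b\in\mathcal R}\psi_0\big(\tr(b_2S-b_1B)\big)\,(\varepsilon q^{-g-1}X)^{\deg b},
\]
where the power series $Z(X)$ does not depend on $B$. Put
\[
\phi_i(Y)=\sum_{\deg b=i,\ b_1=Y}\psi_0(\tr b_2S).
\]
We must show that $\phi_i(Y)=0$ unless $YSY=0$, and that in this case it depends only on the rank of $Y$.

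Let $C\in\Sym_N(\kappa[t])$ be such that $1+Cb$ is regular and invertible at $\infty$. Then $b'=b(1+Cb)^{-1}$ lies in $\mathcal R$, and $J_{b'}=(1+Cb)J_b$. The rational function $\det(1+Cb)$ has degree zero, so $\deg b'=\deg b$. We use this substitution twice.

First take $C$ constant. Then $b\mapsto b'$ permutes the terms of $\phi_i(Y)$, and $b_2'=b_2-YCY$. Hence
\[
\phi_i(Y)=\psi_0(-\tr(C\,YSY))\,\phi_i(Y)
\]
for all symmetric $C$. So $\phi_i(Y)=0$ unless $YSY=0$.

Next let $Y'$ be a symmetric matrix with the same image as $Y$. Then $Y'=Y+YC_0Y$ for a constant symmetric matrix $C_0$, and $\gamma=1+C_0Y$ is invertible because $Y'$ and $Y$ have the same rank. Take $C=tC_0$. For $b_1=Y$ we find
\[
b_1'=Y\gamma^{-1},\qquad b_2'=(1-Y\gamma^{-1}C_0)\,b_2\,\gamma^{-1}={}^t\gamma^{-1}\,b_2\,\gamma^{-1}.
\]
So $b''={}^t\gamma\,b'\gamma$ has $b_1''=Y'$, $b_2''=b_2$ and $\deg b''=\deg b$. The map $b\mapsto b''$ is injective. Exchanging the roles of $Y$ and $Y'$ shows that it is a bijection between the terms of the two sums, so $\phi_i(Y')=\phi_i(Y)$. Thus $\phi_i(Y)$ depends only on the image of $Y$. It is also invariant under the orthogonal group of $S$, which acts transitively on $\mathrm{OGr}_j(\kappa)$ by Witt's theorem.
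\end{proof}

\subsection{Generic pencils}
If $B$ is generic, then Lemma \ref{lem:den} (ii) gives
\begin{equation}\label{eq:generic}
\Den_B(X)=\prod_{v\mid D_B}(1+w_vX^{\deg v}),
\end{equation}
where $w_v=1$ if the Frobenius at $v$ fixes the two points of $\cM_{L_{B,v}}$, and $w_v=-1$ if it exchanges them.

\begin{corollary}\label{cor:unique}
A function in $\mathcal F$ that vanishes at all generic $B$ is zero.
\end{corollary}

\begin{proof}
Every monic $f\in\kappa[t]$ of degree $N$ is proportional to some $D_B$. Indeed, give $\kappa[t]/f$ the form $S'(y,z)=\mathrm{Res}(yz\,\mathrm dt/f)$, and put $B(y,z)=S'(ty,z)$. Since $N$ is odd, a scalar multiple of $S'$ is isometric to $S$.

If $f$ is irreducible, then $\Den_B(X)\equiv1\bmod X^{g+1}$ by \eqref{eq:generic}. If $f$ is a product of irreducible polynomials of degrees $i$ and $N-i$ with $1\le i\le g$, then $\Den_B(X)\equiv1\pm X^i\bmod X^{g+1}$. So the coefficients of $1,X,\dots,X^g$ in $\Den_B(X)$ are linearly independent as functions of generic $B$. By Proposition \ref{prop:ana} they lie in $\mathcal F$, and hence they form a basis of it.
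\end{proof}

\section{The proof of the main theorems}\label{s:proof}

\subsection{The identity for pencils}

\begin{theorem}\label{thm:pencil}
For every $B\in\cA(\kappa)$,
\[
\Den_B(X)=\sum_{i=0}^N\Tr(\Phi\mid\mathcal K_{i,B})\,X^i .
\]
\end{theorem}

\begin{proof}
By Propositions \ref{prop:geo} and \ref{prop:ana} and Corollary \ref{cor:unique}, we may assume that $B$ is generic. Each factor in \eqref{eq:product} is then the sum of the constant functions, on which $\sH_z=1$, and a line on which $\sH_z=-1$. The Frobenius at the closed point $v$ below $z$ acts on this line by $w_v$. So $\mathcal K_{i,B}$ is a sum of lines indexed by the sets of $i$ roots of $D_B$. A set contributes to the trace of $\Phi$ only if it is a union of closed points $v$, and then it contributes the product of their $w_v$. The result agrees with \eqref{eq:generic}.
\end{proof}

\subsection{The proof of Theorems \ref{thm:graded} and \ref{thm:main}}\label{ss:proof}

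\begin{proof}[Proof of Theorem \ref{thm:graded}]
If $d=0$, then $\cM_L$ is a point, $\sH=0$ and $\Den^\varepsilon(X,L)=1$. Let $d\ge1$. By Corollary \ref{cor:transfer} we may assume that $F=\kappa((t))$. By Lemmas \ref{lem:den} (i) and \ref{lem:cancel} we may assume that $a_1,\dots,a_n\ge1$.

For each $i\le n$, take the pencil on $\kappa[t]/t^{a_i}$ constructed in the proof of Corollary \ref{cor:unique}. Its determinant is a constant times $t^{a_i}$, and its cokernel is cyclic. After scaling, its completion at $t=0$ is therefore the sum of $\langle u_it^{a_i}\rangle$ and a self-dual lattice. Let $tS-B$ be the orthogonal sum of these pencils, together with the one-dimensional pencil $t-1$ if $d$ is even. Its dimension $N$ is odd, and $L_{B,0}$ is the sum of $L$ and a self-dual lattice. Choose $c$ so that cancelling this self-dual lattice leaves $L$ with its given sign.

If $d$ is odd, then \eqref{eq:product} has the single factor $H^*(\cM_{L,k})$, and the theorem follows from Proposition \ref{prop:geo} and Theorem \ref{thm:pencil}.

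If $d$ is even, there is a second factor at $t=1$, on which the Hecke operator has the eigenvalues $\pm1$. So on $H^*(\cM_{L,k})$ both $\sH+1$ and $\sH-1$ are semisimple, with eigenvalues in $\{d+1,d-1,\dots,-d-1\}$. This proves the first assertion. Theorem \ref{thm:pencil} gives the required identity multiplied on both sides by the same factor $1\pm X$, which we cancel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:LV} and Theorem \ref{thm:graded},
\[
2\,\Int^r(L)=\sum_{i=0}^d(d-2i)^r\Tr(\Phi\mid\mathcal H_i)=\Big(-2X\frac{\mathrm d}{\mathrm dX}\Big)^r\Big|_{X=1}\big(X^{-d/2}\Den^\varepsilon(X,L)\big).\qedhere
\]
\end{proof}

\begin{example}
Let $n=3$, $\varepsilon=-1$ and $a_1=a_2=a_3=1$. Then $\cM_{L,k}$ consists of two projective lines, and $\Den^-(X,L)=1-qX+qX^2-X^3$ by \cite[Example 4.15.3]{LZ}. Theorem \ref{thm:main} gives
\[
\Int^r(L)=3^r-q\qquad\text{for all odd }r.
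\]
For $r=1$ this is the intersection number $3-q$ computed by Terstiege \cite{Ter}.
\end{example}

\begin{thebibliography}{FYZ2}

\bibitem[Ban]{Ban} K.~Bando, \emph{Derived Satake category and affine Hecke category in mixed characteristics}, preprint (2023).

\bibitem[BM]{BM} B.~Bhatt and A.~Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[BoM]{BoM} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque \textbf{101--102} (1983).

\bibitem[\v CS]{CS} K.~\v Cesnavi\v cius and P.~Scholze, \emph{Purity for flat cohomology}, Ann. of Math. \textbf{199} (2024).

\bibitem[CVX]{CVX} T.-H.~Chen, K.~Vilonen and T.~Xue, \emph{Springer correspondence, hyperelliptic curves, and cohomology of Fano varieties}, Math. Res. Lett. \textbf{27} (2020).

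\bibitem[CZ]{CZ} R.~C.~Chen and B.~Zhu, \emph{Arithmetic Siegel--Weil formula on the product of modular curves}, arXiv:2610.20575.

\bibitem[FYZ1]{FYZ1} T.~Feng, Z.~Yun and W.~Zhang, \emph{Higher Siegel--Weil formula for unitary groups: the non-singular terms}, Invent. Math. \textbf{235} (2024).

\bibitem[FYZ2]{FYZ2} T.~Feng, Z.~Yun and W.~Zhang, \emph{Modularity of higher theta series I: cohomology of the generic fiber}, preprint (2023).

\bibitem[Gro]{Gro} B.~H.~Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986).

\bibitem[GK]{GK} B.~H.~Gross and K.~Keating, \emph{On the intersection of modular correspondences}, Invent. Math. \textbf{112} (1993).

\bibitem[HZZ]{HZZ} Q.~He, Z.~Zhang and B.~Zhu, \emph{Weighted special cycles on Rapoport--Zink spaces with almost self-dual level}, arXiv:2504.07768.

\bibitem[HZ]{HZ} Q.~He and B.~Zhu, \emph{Kudla--Rapoport conjecture for the product of Drinfeld spaces}, arXiv:2612.03101.

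\bibitem[HKW]{HKW} J.~Hilburn, J.~Kamnitzer and A.~Weekes, \emph{BFN Springer theory}, Comm. Math. Phys. \textbf{402} (2023).

\bibitem[HP]{HP} B.~Howard and G.~Pappas, \emph{Rapoport--Zink spaces for spinor groups}, Compos. Math. \textbf{153} (2017).

\bibitem[Kat]{Kat} H.~Katsurada, \emph{An explicit formula for Siegel series}, Amer. J. Math. \textbf{121} (1999).

\bibitem[Kud]{Kud} S.~S.~Kudla, \emph{Central derivatives of Eisenstein series and height pairings}, Ann. of Math. \textbf{146} (1997).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES \textbf{65} (1987).

\bibitem[LZ]{LZ} C.~Li and W.~Zhang, \emph{On the arithmetic Siegel--Weil formula for GSpin Shimura varieties}, Invent. Math. \textbf{228} (2022). Numbering as in arXiv:2106.15038v1.

\bibitem[Li]{Li} X.~Li, \emph{On the arithmetic Siegel--Weil formula for orthogonal Shimura varieties over a general totally real field}, arXiv:2610.31173.

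\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, Princeton University Press, 2020.

\bibitem[Ter]{Ter} U.~Terstiege, \emph{Intersections of arithmetic Hirzebruch--Zagier cycles}, Math. Ann. \textbf{349} (2011).

\bibitem[Var]{Var} Y.~Varshavsky, \emph{Lefschetz--Verdier trace formula and a generalization of a theorem of Fujiwara}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. \textbf{185} (2017).

\end{thebibliography}

\end{document}
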